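\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\sigma_{\mathrm d}}
\newcommand{\ob}{\omega_{\mathrm b}}
\newcommand{\os}{\omega_{\mathrm s}}
\newcommand{\jb}[1]{\langle #1\rangle}
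\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\PI}{PI}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Dynamical phase transition for focusing NLS]{The sharp threshold for the uniform log-Sobolev inequality for the Gibbs measure of the focusing Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the log-Sobolev constant of the focusing Gibbs measure on a circle of length $L$,
$$d\rho\sim\exp\Big(\frac\sigma pL^{1-\frac p2}\int|u|^pdx-\frac12\int|\partial_xu|^2dx-\frac12\int|u|^2dx\Big)\1_{\{\|u\|_{L^2}^2\le KL\}}\,du\,d\bar u,$$
for all $2<p<6$, $K>0$ and $\sigma\ge0$. We prove that it is bounded uniformly in $L$ if and only if $\sigma$ is below an explicit value $\sd$, which is strictly smaller than the threshold for soliton condensation. Below $\sd$, the constant is of order $(\sd-\sigma)^{-2}$ for large $L$, and the Langevin dynamics mixes in time $O(\log L)$. Above $\sd$, the log-Sobolev constant, the relaxation time and the mixing time are all $e^{\Gamma L+o(L)}$, with an explicit $\Gamma>0$.
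\end{abstract}

\maketitle

\section{Introduction}

This paper is about relaxation to the Gibbs measure of the focusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_tu+\partial_x^2u+\beta|u|^{p-2}u=0,\qquad 2<p<6,
\end{equation}
on a long circle $\T_L=\R/L\Z$. The energy of \eqref{NLS} is unbounded from below, and Lebowitz, Rose and Speer \cite{LRS} obtained a probability measure by restricting the mass $\int|u|^2dx$; see also \cite{Bo,OST}. For large $L$, one restricts the mass to be at most $KL$. If $\beta$ is kept fixed, the measure then collapses onto a single soliton \cite{Rider,TW}. Tolomeo and Weber \cite{TW} found that the nonlinearity and the Gaussian fluctuations are in balance when $\beta=\sigma L^{1-p/2}$. This leads to the measures
\begin{equation}\label{Gibbs}
d\rho_{L,\sigma}(u)=\frac1Z\exp\Big(\frac\sigma pL^{1-\frac p2}\int_{\T_L}|u|^pdx\Big)\1_{\{\|u\|_{L^2}^2\le KL\}}\,d\mu_L(u),
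\end{equation}
where $\mu_L$ is the centred Gaussian measure with covariance $(1-\partial_x^2)^{-1}$ on the real Hilbert space $L^2(\T_L;\mathbb C)$. Their equilibrium phase diagram was recently obtained by Forlano, H\"ofer and Tolomeo; see also \cite{FOOT}. We recall it for comparison only.

\begin{proposition}[\cite{FHT}]\label{prop:static}
Let $2<p<6$ and $K>0$. There is an explicit $\sigma_0>0$ such that, as $L\to\infty$:
\begin{enumerate}
\item if $\sigma<\sigma_0$, then $\rho_{L,\sigma}$ converges to the Ornstein--Uhlenbeck measure with mass parameter $\max(1,K^{-2})$;
\item if $\sigma>\sigma_0$, then a positive fraction of the mass condenses into one soliton, and the limit is an Ornstein--Uhlenbeck measure with a larger mass parameter.
\end{enumerate}
\end{proposition}

We ask how long it takes to reach these equilibria. For a probability measure $\rho$, write $\Ent_\rho(g)=\int g\log(g/\int g\,d\rho)\,d\rho$. Let $\LS(\rho)$ and $\PI(\rho)$ be the best constants in the logarithmic Sobolev inequality (LSI) and in the Poincar\'e inequality,
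\begin{equation}\label{LSI}
\Ent_\rho(f^2)\le\LS(\rho)\int\|\nabla f\|_{L^2}^2d\rho,\qquad
\Var_\rho(f)\le\PI(\rho)\int\|\nabla f\|_{L^2}^2d\rho .
\end{equation}
Here $f$ is cylindrical, that is, a $C^1_b$ function of finitely many Fourier coefficients. One always has $2\PI\le\LS$.

The LSI goes back to Gross \cite{Gross}, and the Bakry--\'Emery criterion \cite{BE} gives it for uniformly convex Hamiltonians; see \cite{BGL}. In statistical mechanics the main question is whether the constant is uniform in the volume. A multiscale version of the criterion has produced uniform bounds for the sine-Gordon and $\varphi^4$ models \cite{BB,BD}, and these are the basis of the uniqueness theorem in \cite{BDW}.

For focusing measures, the results known to us concern a fixed circle. The papers \cite{CFL,CFLW} prove a spectral gap and an LSI for models in which a power of the mass replaces the cutoff. With the sharp cutoff, the range $p\le4$ was considered by Blower, Brett and Doust \cite{BBrD} and settled by Li, Li and Tolomeo \cite{LLT}. For $4<p<6$, it is shown in \cite{LLT} that the multiscale criterion with the heat-kernel decomposition does not apply, and the LSI is left open.

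To state our results, let $Q$ be the positive even solution of $-Q''+Q=Q^{p-1}$ in $H^1(\R)$, and let $M_p=\int_\R Q^2dx$. Set
\begin{equation}\label{sd}
a_*=\min\Big(1,\frac{(6-p)K}4\Big),\qquad
\sd=a_*^{-\frac{6-p}2}\Big(\frac{M_p}{K-a_*}\Big)^{\frac{p-2}2}.
\end{equation}
Our first theorem gives the uniform LSI up to $\sd$.

\begin{theorem}\label{thm:LS}
Let $2<p<6$ and $K>0$. Then $\LS(\rho_{L,\sigma})<\infty$ for all $L\ge1$ and $\sigma\ge0$, and the following hold.
\begin{enumerate}
\item[(i)] For every $\sigma_1\in[0,\sd)$,
$$\sup_{L\ge1}\ \sup_{0\le\sigma\le\sigma_1}\LS(\rho_{L,\sigma})<\infty .$$
\item[(ii)] There is $C=C(p,K)$ such that, for every $\sigma\in[0,\sd)$,
$$\frac{C^{-1}}{(\sd-\sigma)^2}\le\liminf_{L\to\infty}\LS(\rho_{L,\sigma})\le\limsup_{L\to\infty}\LS(\rho_{L,\sigma})\le\frac C{(\sd-\sigma)^2}.$$
\item[(iii)] $\LS(\rho_{L,\sd})\to\infty$ as $L\to\infty$.
\end{enumerate}
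\end{theorem}

\begin{remark}
The finiteness statement for $L=2\pi$ answers the question in \cite{LLT} for $4<p<6$. Part (i) also covers the subcritical couplings $\beta=o(L^{1-p/2})$ of \cite{TW}. The proof gives $\limsup_L\PI(\rho_{L,\sigma})\le2$ for every $\sigma<\sd$, so the spectral gap does not detect the divergence in (ii).
\end{remark}

The behaviour above $\sd$ is governed by a free energy of one variable. For $\sigma>0$, the soliton of mass $m$ and its frequency are
\begin{equation}\label{soliton}
Q_m(x)=\Big(\frac{\os(m)}\sigma\Big)^{\frac1{p-2}}Q\big(\sqrt{\os(m)}\,x\big),\qquad
\os(m)=\sigma^{\frac4{6-p}}\Big(\frac m{M_p}\Big)^{\frac{2p-4}{6-p}} .
\end{equation}
The free energy per unit length of $\sqrt L\,Q_m$, together with a Gaussian background that uses at most the remaining mass, is
\begin{equation}\label{F}
F_\sigma(m)=-\frac{6-p}{2(p+2)}\,m\,\os(m)+\frac m2+J(K-m),\qquad J(a)=\frac{(1-a)_+^2}{2a},\qquad 0\le m<K.
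\end{equation}
For $K-m\le1$, this is the function that determines $\sigma_0$ in \cite{FHT}, up to a sign and a change of variable. We have
$$F_\sigma'(m)=\tfrac12\big(\ob(m)-\os(m)\big),\qquad \ob(m):=\max\big(1,(K-m)^{-2}\big).$$
The function $\log(\ob/\os)$ is strictly convex on $(0,K)$ and tends to $+\infty$ at both ends. Its minimum is attained at $m_*=K-a_*$, and vanishes exactly when $\sigma=\sd$. Hence $F_\sigma$ is strictly increasing for $\sigma\le\sd$. For $\sigma>\sd$, it has exactly two critical points, a local maximum $m_-$ and a local minimum $m_+>m_-$. We define
$$\Gamma(\sigma)=F_\sigma(m_-)-\max\big(F_\sigma(0),F_\sigma(m_+)\big)>0\quad\text{for }\sigma>\sd,\qquad\Gamma(\sd)=0 .$$
Our second theorem says that this barrier is the exact growth rate of both constants.

\begin{theorem}\label{thm:Arr}
Let $2<p<6$, $K>0$ and $\sigma\ge\sd$. Then
$$\lim_{L\to\infty}\frac1L\log\LS(\rho_{L,\sigma})=\lim_{L\to\infty}\frac1L\log\PI(\rho_{L,\sigma})=\Gamma(\sigma).$$
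\end{theorem}

The threshold $\sigma_0$ of Proposition~\ref{prop:static} is the coupling at which $F_\sigma(m_+)=F_\sigma(0)$, so $\sd<\sigma_0$. For instance, when $p=4$ and $K\le1$,
$$F_\sigma(m)-F_\sigma(0)=\frac m{2K(K-m)}-\frac{\sigma^2m^3}{96},\qquad\sd=\frac{16}{K^2},\qquad\sigma_0=\frac{18}{K^2}.$$
For $\sd<\sigma<\sigma_0$, the infinite-volume limit is the same as for $\sigma=0$, yet relaxation is exponentially slow because of a metastable soliton.

Let $(T_t)$ be the Markov semigroup of the closure of the form $\int\|\nabla f\|_{L^2}^2d\rho_{L,\sigma}$. Formally, it describes the equation
$$\partial_tu=(\partial_x^2-1)u+\sigma L^{1-\frac p2}|u|^{p-2}u+\sqrt2\,\dot W,$$
driven by space-time white noise and reflected at $\|u\|_{L^2}^2=KL$. Let $t_{\rm mix}$ be the infimum of the times $t$ such that $\|T_tg-1\|_{L^1(\rho_{L,\sigma})}\le\frac12$ for every probability density $g$.

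\begin{corollary}\label{cor:mix}
As $L\to\infty$, we have $t_{\rm mix}=O(\log L)$ if $\sigma<\sd$, and $t_{\rm mix}=e^{\Gamma(\sigma)L+o(L)}$ if $\sigma\ge\sd$.
\end{corollary}

A similar separation between dynamical and static thresholds occurs in the mean-field Potts model \cite{CDLLPS}. The relation between log-Sobolev constants and the slope of a free energy has been established in fixed dimension in \cite{CS}, and for mean-field particle systems in \cite{BBD,Mon,DGR}. These results do not cover \eqref{Gibbs}, which is infinite dimensional for each $L$, has a hard constraint, and for $p>4$ has a Hessian that is unbounded from below on the support.

Our proofs compare $\rho_{L,\sigma}$ with linear tilts of the Gaussian measure conditioned on the ball, which are uniformly log-concave. The nonlinearity is nearly affine on $L^\infty$-balls of radius $o(\sqrt L)$. Only $e^{o(L)}$ such balls matter, and localising to them costs $o(L)$ in the Dirichlet form. This is in the spirit of the theory of low-complexity Gibbs measures \cite{CD,EG,Austin}. For Theorem~\ref{thm:LS}, we show that a function of small energy supported on large fields produces an approximate soliton in equilibrium with its background. There is none below $\sd$, and on small fields the Hamiltonian is convex. For Theorem~\ref{thm:Arr}, we run a path argument in the manner of \cite{HKS} in the space of tilts. The optimal paths come from a convexity property of the NLS energy in mass coordinates.

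We do not determine the rate of divergence at $\sigma=\sd$, beyond showing that it is subexponential, and we do not treat $p=6$.

\section{Preliminaries}

We fix $p$ and $K$, assume $L\ge1$, and write $\jb{f,g}=\operatorname{Re}\int f\bar g\,dx$, $\|\cdot\|_q=\|\cdot\|_{L^q}$ and $\|g\|_{H^1}^2=\|g'\|_2^2+\|g\|_2^2$. Lebesgue measure is not normalised. Constants $c,C$ depend only on $p$, $K$, an upper bound for $\sigma$, and their subscripts. The symbol $o(\cdot)$ refers to $L\to\infty$. Relative entropy is denoted by $\KL(\cdot|\cdot)$. On every interval $I$ of length one,
\begin{equation}\label{Sob}
\|g\|_{L^\infty(I)}^2\le C\|g\|_{L^2(I)}\|g\|_{H^1(I)} .
\end{equation}

For functions on $\T_L$ or on $\R$, we set
\begin{gather*}
\Phi(w)=\frac\sigma p\int|w|^pdx,\qquad N(w)=\sigma|w|^{p-2}w,\qquad H(w)=\frac12\|w'\|_2^2-\Phi(w),\\
\Psi(w)=\frac12\|w\|_{H^1}^2+J(K-\|w\|_2^2),\qquad\cF(w)=\Psi(w)-\Phi(w).
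\end{gather*}
The last two require $\|w\|_2^2<K$, and we let $\cD=\{w\in H^1(\T_L):\|w\|_2^2<K\}$. Put $\alpha=\min(1,p-2)$. If $\|v\|_2^2,\|y\|_2^2\le K$, then the mean value theorem and $|v-y|\le(|v|+|y|)^{1-\alpha}|v-y|^\alpha$ give
\begin{equation}\label{cont}
\|N(v)-N(y)\|_2+|\Phi(v)-\Phi(y)|+|\jb{N(y),v-y}|\le C(\|v\|_\infty+\|y\|_\infty)^{p-2-\alpha}\|v-y\|_\infty^\alpha .
\end{equation}
In particular, $\|N(v)\|_2+\Phi(v)\le C\|v\|_\infty^{p-2}$.

We use two classical facts \cite[Chapter 8]{Caz}. First, for $\omega,\sigma>0$, a nonzero solution $w\in H^1(\R)$ of $-w''+\omega w=N(w)$ equals, up to translation and phase, the soliton $Q_m$ with $\os(m)=\omega$. Second, $Q_m$ minimises $H$ among functions in $H^1(\R)$ of mass $m$. The Pohozaev identities show that $H(Q_m)$ is the first term in \eqref{F}, so $\cF(Q_m)=F_\sigma(m)$.

\subsection{The rescaled measures}

From now on we work with $v=u/\sqrt L$. For $\omega\ge1$, let $\mu^\omega$ be the centred Gaussian measure on $C(\T_L)$ with covariance $L^{-1}(\omega-\partial_x^2)^{-1}$, and let $\mu=\mu^1$. With $B=\{v\in C(\T_L):\|v\|_2^2\le K\}$, the measure \eqref{Gibbs} and the form in \eqref{LSI} become
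$$d\rho=Z^{-1}e^{L\Phi}\1_B\,d\mu,\qquad\cE(f)=\frac1L\int\|\nabla f\|_2^2\,d\rho .$$
We write $\LS$ and $\PI$ for the constants of $\rho_{L,\sigma}$, which are those of $\rho$ relative to $\cE$.

The product formula for $\sinh$ gives
\begin{equation}\label{density}
\frac{d\mu^\omega}{d\mu}=\frac{\sinh^2(\sqrt\omega L/2)}{\sinh^2(L/2)}e^{-\frac L2(\omega-1)\|v\|_2^2}
=\exp\Big(L(\sqrt\omega-1)-\frac L2(\omega-1)\|v\|_2^2+O(1)\Big).
\end{equation}
If $\xi$ has law $\mu^\omega$, then
\begin{equation}\label{xi}
\E\|\xi\|_2^2=\omega^{-\frac12}\coth(\sqrt\omega L/2),\qquad\E\|\xi\|_\infty^q\le C_qL^{1-\frac q2}\quad(q\ge2).
\end{equation}
The second bound follows by applying Kolmogorov's criterion to $\sqrt L\xi$ on unit intervals and summing. Taking $q=4$, we get $\E\|\xi\|_\infty^2\le CL^{-1/2}$.

We shall use Talagrand's transport inequality \cite{Tal,FU} in the following form. Let $w\in H^1$, let $\gamma$ be the translate of $\mu^\omega$ by $w$, and let $\KL(\nu|\gamma)<\infty$. Then there are random variables $v,\xi$ with laws $\nu,\mu^\omega$ such that
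\begin{equation}\label{Tal}
v=w+\xi+\theta,\qquad\E\big[\|\theta'\|_2^2+\omega\|\theta\|_2^2\big]\le\frac2L\KL(\nu|\gamma).
\end{equation}

\begin{lemma}\label{lem:mom}
Let $0<q<4$ and $\eps>0$. For every probability measure $\nu$ on $B$,
\begin{equation}\label{mom}
\E_\nu\|v\|_\infty^q\le\frac\eps L\KL(\nu|\mu)+C_{q,\eps}.
\end{equation}
Moreover, $\int_Be^{L\|v\|_\infty^q}d\mu\le e^{C_qL}$ and $e^{-CL}\le\mu(B)\le Z\le e^{CL}$.
\end{lemma}

\begin{proof}
Write $v=\xi+\theta$ as in \eqref{Tal}. On a unit interval $I$, we have $\|\theta\|_{L^2(I)}\le\sqrt K+\|\xi\|_\infty$. Hence $\|\theta\|_\infty^2\le C(1+\|\xi\|_\infty)\|\theta\|_{H^1}$ by \eqref{Sob}. Since $q<4$, Young's inequality and \eqref{xi} give \eqref{mom}.

Apply \eqref{mom} with $\eps=1$ to $d\nu\propto e^{L\|v\|_\infty^q}\1_{B\cap\{\|v\|_\infty\le R\}}d\mu$. The logarithm of its normalising constant is $L\E_\nu\|v\|_\infty^q-\KL(\nu|\mu)\le C_qL$, and we let $R\to\infty$. Taking $q\in(p-2,4)$ gives $Z\le e^{CL}$. Finally, $\mu^\omega(B)\ge\frac12$ for some $\omega=\omega(K)$ by \eqref{xi}, so $\mu(B)\ge e^{-CL}$ by \eqref{density}.
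\end{proof}

Let $\cC$ be the algebra of $C^1$ functions $f:C(\T_L)\to\R$ with a continuous gradient $\nabla f:C(\T_L)\to L^2$, such that $|f|+\|\nabla f\|_2$ is bounded on $B$ by a multiple of $\exp(\|v\|_\infty^q)$ for some $q<4$. The Fej\'er means $\Pi_k$ are contractions on every $L^q$, and $\Pi_kv\to v$ uniformly for continuous $v$. If $f\in\cC$, then $f\circ\Pi_k$ agrees on $B$ with a cylindrical function. By Lemma~\ref{lem:mom} and dominated convergence, $f\circ\Pi_k$ and its gradient converge to $f$ and $\nabla f$ in $L^q(\1_B\mu)$ for all $q<\infty$. In particular, \eqref{LSI} extends to $\cC$ with the same constants.

\subsection{Entropy bounds}

For $h\in L^2(\T_L)$, define the tilted measure
$$d\pi_h=Z_h^{-1}e^{L\jb{h,v}}\1_B\,d\mu .$$
By H\"older's inequality, $\int|v|^{p-2}|g|^2dx\le\|v\|_4^{p-2}\|g\|_{8/(6-p)}^2$. We may therefore fix $r=r(p,K)>0$ such that
\begin{equation}\label{convex}
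\sd(p-1)\int|v|^{p-2}|g|^2dx\le\frac12\|g\|_{H^1}^2\qquad\text{for all }v\in G:=\{v\in B:\|v\|_4\le2r\}.
\end{equation}

The next lemma combines the Bakry--\'Emery inequality with a bound in terms of the diameter, of the type found in \cite{Bob}. The proof follows Bobkov and Ledoux \cite{BL}.

\begin{lemma}\label{lem:convex}
Let either $\pi=\pi_h$ and $\lambda=L$, or $\pi=\rho(\cdot\,|G)$, $\sigma\le\sd$ and $\lambda=L/2$. If $g\in\cC$ and $\nabla g=a+b$ with $a,b\in L^2(\pi;L^2)$, then
$$\Ent_\pi(g^2)\le\frac2\lambda\int\|a\|_2^2\,d\pi+4\sqrt K\int|g|\,\|b\|_2\,d\pi .$$
In particular, $\Var_\pi(g)\le\lambda^{-1}\int\|\nabla g\|_2^2\,d\pi$.
\end{lemma}

\begin{proof}
Let $c^*(\zeta)=\sup\{\jb{\zeta,z}-\frac\lambda2\|z\|_2^2:\|z\|_2\le2\sqrt K\}$. We claim that, for cylindrical $\phi$,
\begin{equation}\label{PL}
\Ent_\pi(e^\phi)\le\int c^*(\nabla\phi)e^\phi\,d\pi .
\end{equation}
Consider first a finite dimensional probability measure $\pi=e^{-V}dx$ on a compact convex set of diameter at most $2\sqrt K$, with $V-\frac\lambda2\|\cdot\|_2^2$ convex. For $x,y$ in this set and $z=(1-s)x+sy$, we have $x=z+s(x-y)$. Thus, uniformly as $s\downarrow0$,
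$$\phi(x)-(1-s)V(x)-sV(y)\le\phi(z)-V(z)+s\,c^*(\nabla\phi(z))+o(s).$$
The Pr\'ekopa--Leindler inequality gives
$$\Big(\int e^{\phi/(1-s)}d\pi\Big)^{1-s}\le\int e^{\phi+s\,c^*(\nabla\phi)+o(s)}d\pi,$$
and the terms of order $s$ give \eqref{PL}.

The measures in the statement have the form $d\pi\propto e^{LU}\1_Ed\mu$, with $(U,E)=(\jb{h,\cdot},B)$ or $(\Phi,G)$. Let $P_k$ be the orthogonal projection onto the range of $\Pi_k$, and set
$$d\pi^{(k)}\propto e^{LU(\Pi_kv)}\1_E(\Pi_kv)\1_B(P_kv)\,d\mu .$$
The image of $\pi^{(k)}$ under $P_k$ is of the type just considered; in the second case we use \eqref{convex}. Since $E$ is closed and $\Pi_kE\subset E$, the weights converge pointwise to $e^{LU}\1_E$. For fixed $L$ and $h$, they are bounded by a multiple of $\exp(CL\|v\|_\infty^{(p-4)_+})$, which is $\mu$-integrable by Fernique's theorem. Hence $\pi^{(k)}\to\pi$ in total variation, and \eqref{PL} follows.

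For cylindrical $g$, take $\phi=\log(g^2+\eps)$, use $c^*(\zeta_1+\zeta_2)\le\frac1{2\lambda}\|\zeta_1\|_2^2+2\sqrt K\|\zeta_2\|_2$, and let $\eps\to0$. For $g\in\cC$, approximate by $g\circ\Pi_k$ and put the error in the gradient into $a$. The variance bound is the linearisation of the case $b=0$.
\end{proof}

Let $f\in\cC$ be such that $\nu=f^2\rho$ is a probability measure. Put $\psi=(d\rho/d\pi_h)^{1/2}$ and $g=f\psi$. Then $\nabla g=\psi\nabla f+\frac L2g\,(N(v)-h)$. We put the second term into $b$, and the first into either $a$ or $b$. Lemma~\ref{lem:convex} gives, for every $h\in L^2$,
\begin{equation}\label{master}
\KL(\nu|\pi_h)\le\min\big(2\cE(f),\,4\sqrt{KL\,\cE(f)}\big)+2L\sqrt K\,\E_\nu\|N(v)-h\|_2 .
\end{equation}
Only the first moment of $\|N(v)\|_2$ appears here, and \eqref{mom} controls it for every $p<6$.

\begin{lemma}\label{lem:apriori}
If $f\in\cC$ and $\nu=f^2\rho$ is a probability measure, then
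\begin{equation}\label{apriori}
\KL(\nu|\mu)+\KL(\nu|\rho)\le C\big(\sqrt{L\,\cE(f)}+L\big).
\end{equation}
For all $f\in\cC$ and $0<q<4$,
\begin{align}
\Ent_\rho(f^2)&\le C\cE(f)+CL\int f^2d\rho,\label{defect}\\
\int\|v\|_\infty^qf^2d\rho&\le C_q\Big(\int f^2d\rho+\frac{\cE(f)}L\Big).\label{sup}
\end{align}
Finally,
\begin{equation}\label{LSPI}
\LS\le C+CL\,\PI\qquad\text{and}\qquad\LS\le e^{CL}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{master} with $h=0$ and the bound $\mu(B)\ge e^{-CL}$,
$$\KL(\nu|\mu)\le C\sqrt{L\,\cE(f)}+CL\,\E_\nu\|v\|_\infty^{p-2}+CL<\infty .$$
We absorb the middle term using \eqref{mom}. Since $\KL(\nu|\rho)\le\KL(\nu|\mu)+\log Z$, this proves \eqref{apriori}. The bounds \eqref{defect} and \eqref{sup} follow by homogeneity and \eqref{mom}. The first bound in \eqref{LSPI} follows from \eqref{defect} and Rothaus' inequality \cite[Section 5.1]{BGL},
\begin{equation}\label{Rothaus}
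\Ent_\rho(f^2)\le\Ent_\rho\big((f-\E_\rho f)^2\big)+2\Var_\rho(f).
\end{equation}

For a large constant $R$, \eqref{sup} gives $\int f^2d\rho\le2\int_{\{\|v\|_\infty\le R\}}f^2d\rho+\cE(f)$. We have $\rho\le e^{CL}\pi_0$ on $\{\|v\|_\infty\le R\}$, and $\pi_0\le e^{CL}\rho$ everywhere. If $\E_{\pi_0}f=0$, the Poincar\'e inequality for $\pi_0$ therefore gives $\int f^2d\rho\le e^{CL}\cE(f)$. Hence $\PI\le e^{CL}$, which proves the second bound.
\end{proof}

\subsection{The tilted measures in large volume}

For $h\in L^2$, the function $\omega\mapsto\|(\omega-\partial_x^2)^{-1}h\|_2^2+\omega^{-1/2}$ decreases strictly to $0$. Let $\omega_h$ be the smallest $\omega\ge1$ at which it is at most $K$, and let $w_h=(\omega_h-\partial_x^2)^{-1}h$. Then
\begin{equation}\label{wh}
\|w_h\|_2^2+\omega_h^{-\frac12}\le K,\qquad\text{with equality if }\omega_h>1 .
\end{equation}
Equivalently, $\omega_h=\ob(\|w_h\|_2^2)$. Conversely, if $w\in\cD\cap H^2$ and $h=(\ob(\|w\|_2^2)-\partial_x^2)w$, then $w_h=w$. If $\|h\|_2\le R$, then
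\begin{equation}\label{whbound}
\omega_h+\|w_h\|_{H^1}+\Psi(w_h)\le C_R .
\end{equation}
Let $\gamma_h$ be the translate of $\mu^{\omega_h}$ by $w_h$.

\begin{lemma}\label{lem:tilt}
For each $R$, the following hold uniformly in $\|h\|_2\le R$.
\begin{enumerate}
\item[(i)] $L^{-1}\log Z_h=\max_{w\in\cD}\big(\jb{h,w}-\Psi(w)\big)+o(1)$, and the maximum is attained at $w_h$.
\item[(ii)] $\pi_h\le e^{o(L)}\gamma_h$.
\item[(iii)] Every moment of $\|v-w_h\|_\infty+|\jb{h,v-w_h}|$ under $\pi_h$ tends to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\kappa(\omega)=\sqrt\omega-1-\frac12(\omega-1)K$. A direct computation gives
\begin{equation}\label{dual}
\frac m2+J(K-m)=\max_{\omega\ge1}\Big(\kappa(\omega)+\frac{\omega m}2\Big),\qquad\text{attained at }\omega=\ob(m).
\end{equation}
Take $\omega=\omega_h$. For $w\in\cD$,
$$\jb{h,w}-\Psi(w)\le\jb{h,w}-\tfrac12\|w'\|_2^2-\tfrac\omega2\|w\|_2^2-\kappa(\omega)\le\tfrac12\jb{h,w_h}-\kappa(\omega)=:\Lambda,$$
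with equality at $w=w_h$. By \eqref{density} and the Cameron--Martin theorem,
$$Z_h\,d\pi_h=e^{L\Lambda+O(1)}\,e^{\frac L2(\omega-1)(\|v\|_2^2-K)}\1_B\,d\gamma_h .$$
The second exponential is at most $1$ on $B$. For (i) and (ii), it thus suffices to show that its $\gamma_h$-integral $z_h$ over $B$ is at least $e^{-o(L)}$.

Write $v=w_h+\xi$, with $\xi$ of law $\mu^\omega$. In Fourier variables, $\|\xi\|_2^2$ is a sum of independent exponential variables. Its mean is $\omega^{-1/2}+O(e^{-L})$, its variance is comparable to $L^{-1}$, and the sum of the third absolute central moments is $O(L^{-2})$. By the Berry--Esseen theorem, for fixed $\eps>0$, the event $-\eps\le\|\xi\|_2^2-\omega^{-1/2}\le0$ has probability $\frac12+o(1)$. It is invariant under $\xi\mapsto-\xi$, and $\jb{w_h,\xi}$ has variance $O(L^{-1})$. So its intersection with $\{-\eps\le\jb{w_h,\xi}\le0\}$ has probability at least $\frac14-o(1)$. On this intersection, \eqref{wh} gives $v\in B$ and $(\omega-1)(\|v\|_2^2-K)\ge-3\eps\omega$. Hence $z_h\ge\frac18e^{-C_R\eps L}$ for large $L$, and $\eps$ is arbitrary.

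The seminorm $\mathfrak n(g)=\|g\|_\infty+|\jb{h,g}|$ is at most $C_R\|g\|_{H^1}$, and $\E\,\mathfrak n(\xi)=o(1)$. By Gaussian concentration and (ii), $\pi_h(\mathfrak n(v-w_h)>t)\le e^{o(L)-c_RLt^2}$ for $t\ge2\E\,\mathfrak n(\xi)$. This proves (iii).
\end{proof}

We record a consequence that will provide our test measures. Let $W\ge0$ be a Schwartz function on $\R$ of mass $m<K$. Fix $0\le\varphi\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ near $0$, and put
\begin{equation}\label{trunc}
W_L=c_L\varphi(\cdot/L)W,\qquad h=(\ob(m)-\partial_x^2)W_L,
\end{equation}
where $c_L\to1$ is chosen so that $W_L$ has mass $m$. Then $W_L\to W$ in $H^2(\R)$. As a function on $\T_L$, $W_L$ equals $w_h$. Lemma~\ref{lem:tilt} and \eqref{cont} give
\begin{equation}\label{test}
\frac1L\log\frac{d\pi_h}{d(Z\rho)}=\jb{h,v}-\Phi(v)-\frac1L\log Z_h=\cF(W)+o(1)\qquad\text{in }L^1(\pi_h).
\end{equation}

\subsection{Coarse graining}

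Divide $\T_L$ into $n=\lceil L^{9/8}\rceil$ intervals of length $\ell=L/n$, so that $\ell$ is comparable to $L^{-1/8}$. Let $Av$ be the step function obtained by averaging $v$ on each interval. Then
\begin{equation}\label{avg}
\|g-Ag\|_\infty^2\le\ell\|g\|_{H^1}^2 .
\end{equation}
Combining this with \eqref{Tal}, \eqref{apriori} and $\E\|\xi\|_\infty^2\le C\ell$, we get
\begin{equation}\label{osc}
\int\|v-Av\|_\infty^2f^2d\rho\le C\ell\Big(\int f^2d\rho+\frac{\cE(f)}L\Big),\qquad f\in\cC .
\end{equation}

Let $\cY$ be the set of step functions $y$ on these intervals with values in $\ell(\Z+i\Z)$ and $\|y\|_2^2\le K$. Such a function corresponds to a vector $k\in\Z^{2n}$ with $\sum|k_j|\le\sum k_j^2\le K\ell^{-3}$. Hence
\begin{equation}\label{net}
|\cY|\le(4n+1)^{K\ell^{-3}}=e^{o(L)} .
\end{equation}
Rounding the real and imaginary parts of $Av$ towards zero, we find for every $v\in B$ some $y\in\cY$ with
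\begin{equation}\label{round}
\|y\|_\infty\le\|v\|_\infty,\qquad\|y-Av\|_\infty\le3\ell .
\end{equation}

\section{Proof of Theorem \ref{thm:LS}}

Finiteness of $\LS$ is contained in \eqref{LSPI}. In the rest of this section $\sigma\le\sd$, so the constants depend only on $p$ and $K$. We begin with a quantitative form of the fact that, below $\sd$, no soliton satisfies the constraint in \eqref{wh}.

\begin{lemma}\label{lem:ODE}
Let $R\ge1$, $0\le\sigma<\sd$ and $1\le\omega\le R$. Suppose that $w,\theta\in H^1(\R)$ satisfy
$$-w''+\omega w=N(w+\theta),\qquad\|w\|_2^2+\omega^{-\frac12}\le K,\qquad\|w\|_{H^1}\le R,\qquad|w(0)+\theta(0)|\ge R^{-1}.$$
Then $\|\theta\|_{H^1}\ge c_R(\sd-\sigma)$.
\end{lemma}

\begin{proof}
The soliton of frequency $\omega$ has mass $M_\sigma(\omega)=M_p\,\sigma^{-\frac2{p-2}}\omega^{\frac{6-p}{2p-4}}$. Since $a_*$ maximises $a^{\frac{6-p}{p-2}}(K-a)$ on $(0,1]$, the definition \eqref{sd} gives
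\begin{equation}\label{nosol}
M_{\sd}(\omega)+\omega^{-\frac12}\ge K\qquad\text{for all }\omega\ge1 .
\end{equation}

Suppose that there is a sequence $(\sigma_j,\omega_j,w_j,\theta_j)$ as in the statement with $\|\theta_j\|_{H^1}/(\sd-\sigma_j)\to0$. Along a subsequence, $\sigma_j\to\sigma$, $\omega_j\to\omega$, and $w_j\to w$ weakly in $H^1$ and locally uniformly. The limit satisfies $w(0)\ne0$ and $-w''+\omega w=\sigma|w|^{p-2}w$. So $\sigma>0$ and $w$ is a soliton. By \eqref{nosol},
$$\limsup_j\|w_j\|_2^2\le K-\omega^{-\frac12}\le M_\sigma(\omega)=\|w\|_2^2 .$$
Hence $w_j\to w$ in $L^2$, and then in $H^2$ by the equation.

Let $W_j(x)=(\sigma_j/\omega_j)^{\frac1{p-2}}w_j(x/\sqrt{\omega_j})$, translated and multiplied by a phase so as to minimise $\|W_j-Q\|_2$. Then $W_j\to Q$ in $H^2$, and $W_j-Q$ is orthogonal in $L^2$ to $Q'$ and $iQ$. The map $\mathcal T(W)=-W''+W-|W|^{p-2}W$ is $C^1$ from $H^2$ to $L^2$, and $\|\mathcal T(W_j)\|_2=O(\|\theta_j\|_2)$. The derivative $D\mathcal T(Q)$ is a compact perturbation of $1-\partial_x^2$. It acts on real and imaginary parts as two Schr\"odinger operators on the line, whose eigenvalues are simple. So its kernel is spanned by $Q'$ and $iQ$, and it is bounded below on the functions orthogonal to these. Since $\mathcal T(Q)=0$, we conclude that $\|W_j-Q\|_{H^2}=O(\|\theta_j\|_2)$. Scaling back and using \eqref{nosol},
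$$K\ge\|w_j\|_2^2+\omega_j^{-\frac12}\ge M_{\sigma_j}(\omega_j)+\omega_j^{-\frac12}-O(\|\theta_j\|_2)\ge K+c(\sd-\sigma_j)-O(\|\theta_j\|_2).$$
This is impossible for large $j$.
\end{proof}

The main step is to show that the region where convexity may fail has a Dirichlet eigenvalue of order $L$. This is exactly the size of the defect in \eqref{defect}.

\begin{proposition}\label{prop:exit}
There is $c>0$ with the following property. Let $\sigma_1\in[0,\sd)$, and let $L$ be large enough depending on $\sigma_1$. If $\sigma\le\sigma_1$ and $f\in\cC$ vanishes on $\{\|v\|_4\le r\}$, then
$$\cE(f)\ge c^2(\sd-\sigma_1)^2L\int f^2d\rho .$$
\end{proposition}

\begin{proof}
Fix $\eta\in(0,1]$. Suppose that, along a sequence $L\to\infty$, there are couplings $\sigma\le\sigma_1$ and functions $f\in\cC$ vanishing on $\{\|v\|_4\le r\}$, with $\int f^2d\rho=1$ and $\cE(f)\le\eta^2L$. It suffices to show that $\eta\ge c'(\sd-\sigma_1)$ for some $c'=c'(p,K)>0$.

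\smallskip\noindent
\emph{Step 1: localisation.} Take an even $0\le\psi\in C_c^\infty(-1,1)$ with $\sum_{k\in\Z}\psi(t-k)^2=1$. Let $\chi_0(t)=\psi((|t|-1)_+)$, and $\chi_k(t)=\psi(t-k-\operatorname{sgn}k)$ for $k\ne0$. Then $\sum\chi_k^2=1$ and $\sum(\chi_k')^2\le C$. Moreover, $\chi_k(t)\ne0$ implies $|k|\le|t|$ and $|t-k|\le2$.

Let $a_1(v),\dots,a_{2n}(v)$ be the real and imaginary parts of the values of $Av$. Their gradients are orthogonal and have norm $\ell^{-1/2}$. For the step function $y$ corresponding to $k\in\Z^{2n}$, set
$$X_y(v)=\prod_{j=1}^{2n}\chi_{k_j}\big(a_j(v)/\ell\big).$$
Then $\sum_yX_y^2=1$ and $\sum_y\|\nabla X_y\|_2^2\le Cn\ell^{-3}\le CL^{3/2}$. If $v\in B$ and $X_y(v)\ne0$, then $y\in\cY$ and \eqref{round} holds. Since $\sum_yX_y\nabla X_y=0$, we have the IMS localisation formula (see \cite{CFKS}):
\begin{equation}\label{IMS}
\sum_y\cE(X_yf)=\cE(f)+\frac1L\int f^2\sum_y\|\nabla X_y\|_2^2\,d\rho\le\eta^2L+C\sqrt L\le2\eta^2L
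\end{equation}
for large $L$.

\smallskip\noindent
\emph{Step 2: choice of a cell.} Let $(v,y)$ have the joint law $X_y(v)^2f(v)^2d\rho(v)$. Given $y$, the law of $v$ is $\nu_y=f_y^2\rho$, where $f_y$ is $X_yf$ normalised in $L^2(\rho)$. By \eqref{IMS}, \eqref{round} and \eqref{sup}, we have $\E\,\cE(f_y)\le2\eta^2L$ and $\E\|y\|_\infty\le C$. By \eqref{osc} and \eqref{round}, $\E\|v-y\|_\infty^2\to0$. Thus $\|N(v)-N(y)\|_2\to0$ in probability, by \eqref{cont}. This variable is at most $C\|v\|_\infty^{p-2}$, which is uniformly integrable by \eqref{sup}, because $p-2<4$. So its mean tends to $0$. By Markov's inequality, we can fix $y\in\cY$ such that
$$\cE(f_y)\le8\eta^2L,\qquad\|y\|_\infty\le C,\qquad\E_{\nu_y}\big[\|v-y\|_\infty+\|N(v)-N(y)\|_2\big]=o(1).$$

\smallskip\noindent
\emph{Step 3: the soliton equation.} Let $h=N(y)$, so that $\|h\|_2\le C$. By \eqref{master} and Lemma~\ref{lem:tilt}(ii),
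$$\KL(\nu_y|\gamma_h)\le\KL(\nu_y|\pi_h)+o(L)\le17\eta^2L$$
for large $L$. By \eqref{Tal}, a sample of $\nu_y$ can be written as $v=w_h+\xi+\theta$, with $\E\|\theta\|_{H^1}^2\le34\eta^2$ and $\E\|\xi\|_\infty=o(1)$. Almost surely, $r^4\le\|v\|_4^4\le K\|v\|_\infty^2$. Also, $\|\theta\|_{H^1}\le9\eta$ with probability at least $\frac12$. Choosing a suitable realisation, we obtain $\theta\in H^1(\T_L)$ with
$$\|\theta\|_{H^1}\le9\eta,\qquad\|y-w_h-\theta\|_\infty=o(1),\qquad\|w_h+\theta\|_\infty\ge r^2K^{-\frac12}-o(1).$$

Translate so that $|w_h+\theta|$ is largest at $0$, and regard all functions as defined on $[-\frac L2,\frac L2]$. By \eqref{whbound}, along a subsequence $\sigma$ and $\omega_h$ converge, and $w_h$ and $\theta$ converge locally uniformly to functions in $H^1(\R)$. We can pass to the limit in the equation $-w_h''+\omega_hw_h=N(y)$. The inequality in \eqref{wh} and the $H^1$ bounds are preserved by lower semicontinuity. The limits therefore satisfy the hypotheses of Lemma~\ref{lem:ODE}, with $R=R(p,K)$ and a coupling at most $\sigma_1$. Hence $9\eta\ge c_R(\sd-\sigma_1)$.
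\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LS}]
\emph{Upper bounds.} Let $\sigma\le\sigma_1<\sd$, let $L$ be large depending on $\sigma_1$, and put $D=(\sd-\sigma_1)^{-2}$. Choose smooth functions $\zeta_0,\zeta_1$ of $\|v\|_4^4$ such that $\zeta_0^2+\zeta_1^2=1$, $\zeta_1=0$ for $\|v\|_4\le r$, and $\zeta_0=0$ for $\|v\|_4\ge2r$. Then
$$\|\nabla\zeta_i\|_2^2\le C\|v\|_6^6\,\1_{\{\|v\|_4\le2r\}}\le C\|v\|_\infty^2 .$$
By \eqref{sup}, every $f\in\cC$ satisfies
\begin{equation}\label{split}
\cE(\zeta_0f)+\cE(\zeta_1f)\le C\Big(\cE(f)+\int f^2d\rho\Big).
\end{equation}
Proposition~\ref{prop:exit} now gives
\begin{equation}\label{outside}
\int_{B\setminus G}f^2d\rho\le\int(\zeta_1f)^2d\rho\le\frac{CD}L\Big(\cE(f)+\int f^2d\rho\Big).
\end{equation}
Taking $f=1$ shows that $\rho(G)\ge\frac12$. If $\int_Gf\,d\rho=0$, then $\int_Gf^2d\rho\le2\cE(f)$ by Lemma~\ref{lem:convex}. Adding \eqref{outside}, we obtain $\PI\le2+o(1)$.

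Since $\zeta_0f$ vanishes on $B\setminus G$, Lemma~\ref{lem:convex} also gives
$$\Ent_\rho(\zeta_0^2f^2)=\rho(G)\Ent_{\rho(\cdot|G)}(\zeta_0^2f^2)+\log\frac1{\rho(G)}\int\zeta_0^2f^2d\rho\le4\cE(\zeta_0f)+\int f^2d\rho .$$
For $\zeta_1f$ we use \eqref{defect} and \eqref{outside}. The functional $\Ent_\rho$ is convex and homogeneous of degree one, hence subadditive. Together with \eqref{split}, this yields
$$\Ent_\rho(f^2)\le\Ent_\rho(\zeta_0^2f^2)+\Ent_\rho(\zeta_1^2f^2)\le CD\Big(\cE(f)+\int f^2d\rho\Big).$$
By \eqref{Rothaus} and the bound on $\PI$, we get $\LS\le CD$ for large $L$. This is the upper bound in (ii). The remaining values of $L$ are covered by \eqref{LSPI}, which proves (i).

\smallskip\noindent
\emph{Lower bounds.} Let $\sigma\le\sd$, and let $W$ be the soliton of mass $m_*$ for the coupling $\sd$. Its frequency is $\ob(m_*)$. Hence the function $h$ in \eqref{trunc} satisfies $\|h-\sd W_L^{p-1}\|_2\to0$. Take $f=(d\pi_h/d\rho)^{1/2}\in\cC$. By Lemma~\ref{lem:tilt}(iii) and \eqref{cont},
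$$\frac{\cE(f)}L=\frac14\E_{\pi_h}\|h-N(v)\|_2^2\longrightarrow\frac14(\sd-\sigma)^2\|W^{p-1}\|_2^2 .$$
By Lemma~\ref{lem:tilt}(i), $Z\ge\mu(B)=e^{-LJ(K)+o(L)}$. So \eqref{test} gives
$$\frac1L\Ent_\rho(f^2)=\cF(W)+\frac1L\log Z+o(1)\ge F_{\sd}(m_*)-F_{\sd}(0)-o(1).$$
The difference on the right is positive, because $F_{\sd}$ is strictly increasing. This proves the lower bound in (ii), and also (iii).
\end{proof}

\section{Proof of Theorem \ref{thm:Arr}}

In this section $\sigma\ge\sd$ is fixed, and we write $F=F_\sigma$ and $\Gamma=\Gamma(\sigma)$. We first construct paths along which $\cF$ rises by at most $\Gamma+o(1)$. We then bound $\PI$ from above and from below.

\subsection{The free energy landscape}

Fix a minimiser $m_0$ of $F$. From the shape of $F$ described in the introduction,
\begin{equation}\label{oneD}
F(m')\le F(m)+\Gamma\qquad\text{whenever $m'$ lies between $m$ and $m_0$.}
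\end{equation}
Indeed, $F$ can increase on the way from $m$ to $m_0$ only if $m$ lies in the other well. In that case $F(m)\ge\max(F(0),F(m_+))$ and $F(m')\le\max(F(m),F(m_-))$.

For $0\le W\in H^1(\R)$ of mass less than $K$, define a function on $\T_L$ by
$$W^\sharp(x)=\Big(\sum_{j\in\Z}W(x+jL)^2\Big)^{\frac12}.$$
The map $W\mapsto W^\sharp$ is $1$-Lipschitz in $L^2$ and preserves the mass. We have $\|(W^\sharp)'\|_2\le\|W'\|_2$ by the Cauchy--Schwarz inequality, and $\|W^\sharp\|_p\ge\|W\|_p$ because $p>2$. Hence $\cF(W^\sharp)\le\cF(W)$. Set $w_*=Q_{m_0}^\sharp$.

\begin{lemma}\label{lem:path}
Let $R>0$, and let $L$ be large. For every $w\in\cD$ with $\|w\|_\infty\le R$, there is a path in $\cD$ from $w$ to $w_*$, continuous in $L^2$, along which $\cF\le\cF(w)+\Gamma+o(1)$. The error is uniform in $w$.
\end{lemma}

\begin{proof}
\emph{Step 1: removing the phase.} Follow $(|w|-s)_+w/|w|$ for $0\le s\le\ell$. The mass and the norm of the derivative do not exceed those of $w$, so $\Psi\le\Psi(w)$. By \eqref{cont}, $\Phi$ changes by $o(1)$.

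For large $L$ we have $\ell^2L>4K$, so the open set $\{|w|>\ell/2\}$ is not the whole circle. Its compact subset $\{|w|\ge\ell\}$ is therefore covered by finitely many disjoint closed arcs on which $w\ne0$. Lift the argument of $w$ on these arcs and interpolate linearly between them. This gives a real $\phi\in H^1(\T_L)$ such that the endpoint of our path is $\varrho e^{i\phi}$, with $\varrho=(|w|-\ell)_+$. Now follow $\varrho e^{is\phi}$ from $s=1$ to $s=0$. The squared norm of the derivative is $\|\varrho'\|_2^2+s^2\|\varrho\phi'\|_2^2$, so $\cF$ does not increase.

Cutting the circle at a zero of $\varrho$, we write $\varrho=W^\sharp$ with $0\le W\in H^1(\R)$ and $\cF(W)=\cF(\varrho)$. It remains to join $W$ to $Q_{m_0}$ through nonnegative functions on $\R$, and to apply $\sharp$. Let $m$ be the mass of $W$. If $m=0$, we go directly to Step 3.

\smallskip\noindent
\emph{Step 2: descent at fixed mass.} Convolve $W$ with $\frac1{2\tau}e^{-|x|/\tau}$ and normalise the mass to $m$. This converges to $W$ in $H^1$ as $\tau\to0$. We follow it up to a value of $\tau$ so small that $\cF$ increases by at most $1/L$. The endpoint $W_0$ is positive and $C^1$, and $W_0'/W_0$ is bounded. The function $W_1=Q_m$ has the same properties.

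For $i=0,1$, let $x_i:(0,m)\to\R$ be the inverse of $x\mapsto\int_{-\infty}^xW_i^2$, and let $U_i=W_i^2\circ x_i$. Then $x_i'=1/U_i$, and $U_i'=2(W_i'/W_i)\circ x_i$ is bounded. Also, $U_i$ tends to $0$ at both ends of $(0,m)$. For $0\le t\le1$, define
$$U_t=\big((1-t)U_0^2+tU_1^2\big)^{\frac12},\qquad x_t(s)=(1-t)x_0(\tfrac m2)+\int_{m/2}^s\frac{ds'}{U_t(s')} .$$
This is consistent at $t=1$, since $Q_m$ is even. As $U_t(s)=O(\min(s,m-s))$, the map $x_t$ is a diffeomorphism onto $\R$. Let $W_t=(U_t\circ x_t^{-1})^{1/2}$. A change of variables gives
$$\|W_t\|_2^2=m,\qquad H(W_t)=\int_0^m\Big(\frac18(U_t')^2-\frac\sigma p(U_t^2)^{\frac{p-2}4}\Big)ds .$$
The last functional is convex in $U_t^2$, as in the theory of sublinear elliptic equations \cite{DS}. Indeed, $(U_t')^2\le(1-t)(U_0')^2+t(U_1')^2$ by the Cauchy--Schwarz inequality, and $z\mapsto z^{(p-2)/4}$ is concave because $p<6$. Therefore
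$$H(W_t)\le(1-t)H(W_0)+tH(Q_m)\le H(W_0),$$
and so $\cF(W_t)\le\cF(W_0)$. The path $W_t$ is pointwise continuous in $t$ and has constant $L^2$ norm, so it is continuous in $L^2$.

\smallskip\noindent
\emph{Step 3: changing the mass.} We have reached $Q_m$, with $F(m)\le\cF(w)+o(1)$. Follow the solitons $Q_{m'}$ from $m'=m$ to $m'=m_0$, and use \eqref{oneD}.
\end{proof}

\subsection{The upper bound}

Let $\Phi^*(h)=\sup_{v\in L^p}(\jb{h,v}-\Phi(v))$. As in Toland's duality \cite{Tol}, consider
$$\cG(h,w)=\Phi^*(h)-\jb{h,w}+\Psi(w),\qquad h\in L^2,\ w\in\cD .$$
This function is convex in $h$, and $\cG(h,w)\ge\cF(w)$. Since $\Phi^*(N(y))=\jb{N(y),y}-\Phi(y)$ for bounded $y$,
\begin{equation}\label{Breg}
\cG(N(y),w)=\cF(w)+\Phi(w)-\Phi(y)-\jb{N(y),w-y}.
\end{equation}

\begin{lemma}\label{lem:edge}
Let $\|h_0\|_2,\|h_1\|_2\le R$. Suppose that $\cG(h_0,w)\le b$ and $\cG(h_1,w)\le b$ for some $w\in\cD$. Then, for all $f\in\cC$,
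$$\Var_{\pi_{h_0}}(f)+\big(\E_{\pi_{h_1}}f-\E_{\pi_{h_0}}f\big)^2\le e^{Lb+o(L)}Z\,\cE(f),$$
where the error is uniform for fixed $R$.
\end{lemma}

\begin{proof}
Let $h_s=(1-s)h_0+sh_1$. Since $\Phi(v)\ge\jb{h_s,v}-\Phi^*(h_s)$, Lemma~\ref{lem:tilt}(i) gives
$$Z\rho\ge e^{-L\Phi^*(h_s)}Z_{h_s}\pi_{h_s}\ge e^{-L\cG(h_s,w)-o(L)}\pi_{h_s}\ge e^{-Lb-o(L)}\pi_{h_s}.$$
By Lemma~\ref{lem:convex}, $\Var_{\pi_{h_s}}(f)\le e^{Lb+o(L)}Z\,\cE(f)$ and $\Var_{\pi_{h_s}}(\jb{h_1-h_0,v})\le4R^2/L$. We conclude by applying the Cauchy--Schwarz inequality to
$$\frac d{ds}\E_{\pi_{h_s}}f=L\Cov_{\pi_{h_s}}\big(f,\jb{h_1-h_0,v}\big)$$
and integrating in $s$.
\end{proof}

\begin{proposition}\label{prop:upper}
We have $\PI\le e^{\Gamma L+o(L)}$.
\end{proposition}

\begin{proof}
Let $f\in\cC$ have mean zero under $\pi_{N(w_*)}$. By \eqref{sup} and \eqref{osc}, we can fix a constant $R$ such that
\begin{equation}\label{toS}
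\int f^2d\rho\le2\int_Sf^2d\rho+\cE(f),\qquad S=\big\{v\in B:\|v\|_\infty\le R,\ \|v-Av\|_\infty\le R\sqrt\ell\big\}.
\end{equation}
If $v\in S$ and $y$ is as in \eqref{round}, then $\Phi(v)=\jb{N(y),v}-\Phi^*(N(y))+o(1)$ by \eqref{cont}. So Lemma~\ref{lem:tilt}(i) gives
\begin{equation}\label{mixture}
\1_S\,Z\rho\le\sum_{y\in\cY,\ \|y\|_\infty\le R}e^{-Lb_y+o(L)}\pi_{N(y)},\qquad b_y=\cG\big(N(y),w_{N(y)}\big).
\end{equation}

Fix $y$ in this sum, and let $h=N(y)$. All bounds below are uniform in $y$. We have $\cF(w_h)\le b_y$. By \eqref{whbound}, we also have $\cF(w_h)\le C$ and $\|w_h\|_\infty\le C$. Consider the path from $w_h$ to $w_*$ given by Lemma~\ref{lem:path}. By \eqref{Sob},
$$\cF(w)\ge\tfrac12\|w\|_{H^1}^2-C\|w\|_{H^1}^{(p-2)/2},\qquad w\in\cD .$$
So the path is bounded in $H^1$, and hence continuous in $L^\infty$. By \eqref{avg} and \eqref{round}, each of its points is within $\delta=C\sqrt\ell$ of $\cY$ in $L^\infty$.

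Take a shortest sequence $z_0=w_h,z_1,\dots,z_k=w_*$ of points on the path with $\|z_{i+1}-z_i\|_\infty\le2\delta$. By minimality, a ball of radius $\delta$ in $L^\infty$ contains at most two of the $z_i$. Hence $k\le2|\cY|=e^{o(L)}$. By \eqref{Breg} and \eqref{cont}, both $\cG(N(z_i),z_i)$ and $\cG(N(z_{i+1}),z_i)$ are at most $b_y+\Gamma+o(1)$. Also, $\cG(h,z_0)=b_y$. Thus Lemma~\ref{lem:edge} applies to each consecutive pair in the sequence $h,N(z_0),\dots,N(z_k)$. Summing the differences of the means, we get
$$\int f^2d\pi_h\le(k+2)^2e^{L(b_y+\Gamma)+o(L)}Z\,\cE(f)=e^{L(b_y+\Gamma)+o(L)}Z\,\cE(f).$$
We insert this into \eqref{mixture}. The factors $e^{Lb_y}$ and $Z$ cancel, and \eqref{net} gives $\int_Sf^2d\rho\le e^{\Gamma L+o(L)}\cE(f)$. The claim follows from \eqref{toS}.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
If $\sigma>\sd$, then $\PI\ge e^{\Gamma L-o(L)}$.
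\end{proposition}

\begin{proof}
Fix a small $\eps>0$. We measure the condensed mass by
$$\mathfrak m(v)=\int_{\T_L}(|v|-\eps)_+^2\,dx .$$
This function belongs to $\cC$, and $\|\nabla\mathfrak m\|_2\le2\sqrt K$ on $B$. Let $f$ be a smooth function of $\mathfrak m$, equal to $0$ for $\mathfrak m\le m_--\eps$ and to $1$ for $\mathfrak m\ge m_-+\eps$.

\smallskip\noindent
\emph{The two wells.} Apply \eqref{test} and Lemma~\ref{lem:tilt}(iii) with $W=Q_m$, for $m\in\{0,m_+\}$. This gives
$$Z\rho\big(\|v-W_L\|_\infty\le\eps\big)\ge e^{-LF(m)-o(L)} .$$
On this event, $(W_L-2\eps)_+\le(|v|-\eps)_+\le W_L$. For small $\eps$ and large $L$, we therefore have $f=0$ there if $m=0$, and $f=1$ there if $m=m_+$. Consequently,
\begin{equation}\label{var}
Z\Var_\rho(f)\ge\frac Z2\min\big(\rho(f=0),\rho(f=1)\big)\ge e^{-L\max(F(0),F(m_+))-o(L)} .
\end{equation}

\smallskip\noindent
\emph{The bottleneck.} By Lemma~\ref{lem:mom}, $Z\rho(\|v\|_\infty>R)\le e^{(C-R)L}$. Fix $R$, independent of $\eps$, such that this is at most $e^{-LF(m_-)}$. Then
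\begin{equation}\label{energy}
Z\,\cE(f)\le C_\eps\big(Z\rho(\Sigma)+e^{-LF(m_-)}\big),\qquad\Sigma=\{v\in B:\|v\|_\infty\le R,\ |\mathfrak m(v)-m_-|\le\eps\}.
\end{equation}
We may assume that $\rho(\Sigma)>0$. Let $\nu=\rho(\cdot\,|\Sigma)$ and $\omega=\ob(m_-)$, and recall $\kappa$ from \eqref{dual}. By \eqref{density},
$$\KL(\nu|\mu^\omega)\le-\log\big(Z\rho(\Sigma)\big)+L\,\E_\nu\Phi-L\kappa(\omega)+O(1).$$
Writing $v=\xi+\theta$ as in \eqref{Tal}, we obtain
\begin{equation}\label{bottle}
-\frac1L\log\big(Z\rho(\Sigma)\big)\ge\kappa(\omega)+\E\Big[\frac12\|\theta'\|_2^2+\frac\omega2\|\theta\|_2^2-\Phi(v)\Big]-o(1).
\end{equation}

The quantity in brackets is always at least $-C_R$. With probability $1-o(1)$, we have $\|\xi\|_\infty\le\eps^2$. In that case, $\vartheta=(|\theta|-\eps-\eps^2)_+$ satisfies
$$0\le(|v|-\eps)_+-\vartheta\le2\eps^2\,\1_{\{|v|>\eps\}} .$$
The set $\{|v|>\eps\}$ has measure at most $K\eps^{-2}$. Hence $\|\vartheta\|_2^2=m_-+O(\eps)$, and $\vartheta$ has a zero when $L$ is large. Cutting the circle there, we can regard $\vartheta$ as an element of $H^1(\R)$, so $H(\vartheta)\ge H(Q_{m_-})-C\eps$. Moreover, $\||v|-\vartheta\|_\infty\le3\eps$, so $\Phi(v)\le\Phi(\vartheta)+C_R\eps^\alpha$ by \eqref{cont}. Since $\vartheta\le|\theta|$ and $|\vartheta'|\le|\theta'|$, the bracket is then at least $H(Q_{m_-})+\frac\omega2m_--C_R\eps^\alpha$.

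By \eqref{dual}, the right-hand side of \eqref{bottle} is thus at least $F(m_-)-C_R\eps^\alpha-o(1)$. Together with \eqref{var} and \eqref{energy}, this gives $\liminf L^{-1}\log\PI\ge\Gamma-C_R\eps^\alpha$. We let $\eps\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Arr} and Corollary \ref{cor:mix}}

\begin{proof}[Proof of Theorem \ref{thm:Arr}]
By \eqref{LSPI}, we have $2\PI\le\LS\le C+CL\,\PI$. So it suffices to treat $\PI$. The upper bound is Proposition~\ref{prop:upper}. For $\sigma>\sd$, the lower bound is Proposition~\ref{prop:lower}. For $\sigma=\sd$, Theorem~\ref{thm:LS}(iii) and \eqref{LSPI} give $\PI\ge1/L$ for large $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mix}]
Here $\sigma\ge0$ is arbitrary. The gradient form of a log-concave probability measure on a separable Hilbert space, whose support spans the space, is closable \cite{ASZ}. This applies to $\pi_0$. Since $\rho$ is equivalent to $\pi_0$ and $\pi_0\le e^{CL}\rho$, the form $\cE$ is closable too. By Fatou's lemma, \eqref{LSI} and the bound on $\KL(\nu|\rho)$ in \eqref{apriori} extend to the domain of the closure.

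Let $g$ be a probability density that is bounded above and away from zero. Such densities are dense in $L^1(\rho)$ among all densities. The entropy $e(t)=\Ent_\rho(T_tg)$ satisfies $e'(t)\le-4\cE(\sqrt{T_tg})$; see \cite[Section 5.2]{BGL}. By \eqref{apriori}, $e'\le-ce^2/L$ as long as $e\ge CL$. Hence $e(1)\le CL$, whatever $g$ is. The LSI then gives $e(t)\le CL\exp(-4(t-1)/\LS)$ for $t\ge1$. By Pinsker's inequality,
$$t_{\rm mix}\le1+C\,\LS\cdot\log(2L).$$
Conversely, if $t>t_{\rm mix}$, then $T_t-\E_\rho$ has norm at most $\frac12$ on $L^1(\rho)$. By symmetry and interpolation, the same holds on $L^2(\rho)$, where its norm is $e^{-t/\PI}$. So $t_{\rm mix}\ge\PI\cdot\log2$. The corollary now follows from Theorems~\ref{thm:LS} and~\ref{thm:Arr}.
\end{proof}

\end{document}
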